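# Negligible-error extractors for affine sources of polylogarithmic entropy and for two sources of entropy $\tilde O(\sqrt n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct polynomial-time extractors with error $\varepsilon$ for affine sources in $\mathbb F_2^n$ of dimension $\log^{O(1)}(n/\varepsilon)$. This solves the problem of extracting with negligible error from affine sources of polylogarithmic entropy. We also extract with error $\varepsilon$ from two independent sources, and even from their sum, whenever their min-entropies satisfy $k_1k_2\ge n\log^{O(1)}(n/\varepsilon)$. Both constructions start from the geometrically increasing lengths in Li's 2010 privacy amplification protocol.

## 1. Introduction

Logarithms are binary, $H_\infty$ is min-entropy, and $\Delta$ is statistical distance. An *affine source* is uniform on an affine subspace of $\mathbb F_2^n$. A *sumset source* is $A+B$, where $A,B\in\mathbb F_2^n$ are independent.

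Polynomial-time extractors for polylogarithmic entropy are known for two sources [CZ19], affine sources [Li16] and sumset sources [CL22]. Their error is $n^{-\Omega(1)}$. Cryptography needs negligible error, $n^{-\omega(1)}$, and the known constructions with negligible error need far more entropy.

### Previous results with negligible error

**Two sources.** Inner product works above entropy rate $1/2$ [CG88]. Raz [Raz05] allows one source to have polylogarithmic entropy if the other has rate above $1/2$. Bourgain [Bou05] went slightly below rate $1/2$, and Lewko [Lew26] reached every rate above $1/3$.

Li [Li26] recently obtained every constant rate with error $2^{-\Omega(n)}$, and entropy $O(n/\log n)$ with error close to $2^{-\sqrt n}$. Doron and Goodman obtained entropy $k\ge n^{1-\alpha}$ with error $2^{-k^\alpha}$ for some constant $\alpha>0$. I know their work only through its description in [Li26], which leaves $\alpha$ unspecified. (The preprint ECCC TR16-106 announced polynomial entropy. I recall that it was withdrawn, and [Li26] treats the problem as open.)

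**Sumset sources.** Li [Li26] handles constant, and slightly subconstant, entropy rates.

**Affine sources.** Bourgain [Bou07] handles every constant rate. Yehudayoff [Yeh11] and Li [Li11] reach dimension $O(n/\sqrt{\log\log n})$. Non-malleable versions for linear and sublinear entropy appear in [NMA26]. I know of no earlier construction for dimension $n^{o(1)}$.

### New results

In both theorems, $C$ is an absolute constant, $n\ge2$, and $0<\varepsilon\le1/2$. The running time is a fixed polynomial in $n$.

**Theorem 1.** For every integer $k$ with $\log^C(n/\varepsilon)\le k\le n$, there is a polynomial-time function $\mathrm{Ext}:\mathbb F_2^n\to\mathbb F_2^{\lfloor k/2\rfloor}$ whose output is $\varepsilon$-close to uniform on every affine source of dimension at least $k$.

**Theorem 2.** Let $k_1\le k_2\le n$ be positive integers with
$$k_1k_2\ge n\log^C(n/\varepsilon),$$
and let $m=\lfloor k_1/100\rfloor$. There is a polynomial-time function $\mathrm{Ext}:\mathbb F_2^n\to\mathbb F_2^m$ such that, for all independent $A,B$ with $H_\infty(A)\ge k_1$ and $H_\infty(B)\ge k_2$,
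$$\Delta\big((A,\mathrm{Ext}(A+B)),(A,U_m)\big)\le\varepsilon,\qquad \Delta\big((B,\mathrm{Ext}(A+B)),(B,U_m)\big)\le\varepsilon .$$

Applying Theorem 2 to $(X,0)+(0,Y)\in\mathbb F_2^{2n}$ gives a strong two-source extractor. For any constants $\delta,a>0$, it achieves the following parameters.

| First entropy | Second entropy | Error |
|---|---|---|
| $\sqrt n\,\mathrm{polylog}\,n$ | $\sqrt n\,\mathrm{polylog}\,n$ | $n^{-\log n}$ |
| $n^{1/2+\delta}$ | $n^{1/2+\delta}$ | $2^{-n^{\Omega(\delta)}}$ |
| $\mathrm{polylog}\,n$ | $n/\log^a n$ | $n^{-\log n}$ |

Thus entropy $n^{1-\alpha}$ suffices for every $\alpha<1/2$, even for sumsets. The last row removes Raz's requirement that one source have rate above $1/2$.

I do not obtain negligible error for two general sources that both have polylogarithmic entropy. At constant entropy rate, [Li26] has better error and output length.

### The approach

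The privacy amplification protocol of [Li10] processes several correlated rows at once, only one of which need be random. Its string lengths grow by a factor larger than the number of rows. The next string of the good row therefore has more entropy than all rows together have revealed.

Section 3 uses this idea to produce bits with limited independence. Its formulation follows the affine correlation breakers of [CGL21, CL22].

In Section 4 these bits elect a seed: each of polynomially many candidates faces $n\cdot\mathrm{polylog}(n/\varepsilon)$ rare vetoes, and the names of the survivors form the seed. This is related to the Ajtai–Linial function [AL93] and its uses in [CZ19, BCDT19].

The seed selects a linear map that condenses the source. The difficulty is that the election reads the entire source, so we cannot condition on what it reveals. We show instead that its outcome is approximated by a combination of events "these few candidates survive". Each such event is a single NOR of vetoes.

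- Over the reals, this NOR is approximated by a sum of terms that each reveal few bits. The length comparison of [Li10] then applies term by term, giving Theorem 2.
- Over $\mathbb F_2$, it is approximated by a polynomial of polylogarithmic degree. A correlation bound then gives Theorem 1.

## 2. Tools

We use five published results.

**(T1) Lossless condensers [GUV09, Theorem 3.3].** Let $q,h$ be powers of two, and let $E$ be irreducible of degree $\nu$ over $\mathbb F_q$. View $f\in\mathbb F_2^\nu$ as a polynomial of degree less than $\nu$. For $y\in\mathbb F_q$, put
$$\Gamma_y(f)=\big((f^{h^i}\bmod E)(y)\big)_{0\le i<\mu}.$$
Every set $S$ with $|S|\le h^\mu$ satisfies $\mathbb E_y|\Gamma_y(S)|\ge(1-\nu h\mu/q)|S|$.

These maps are $\mathbb F_2$-linear. The fields and irreducible polynomials can be constructed in deterministic polynomial time [Sho90].

**(T2) Strong seeded extractors [GUV09].** For large $d$ and $\gamma\ge2^{-\sqrt d}$, there is an explicit strong extractor for $d$-bit sources of min-entropy $d/2$. It has error $\gamma$, seed length $O(\log(d/\gamma))$, and any output length up to $d/4$.

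**(T3) Non-malleable extractors [CGL16, Theorem 1].** There is a constant $0<\kappa\le1$ such that, for large $r$, an explicit function $\mathrm{nm}:\{0,1\}^r\times\{0,1\}^r\to\{0,1\}$ has the following property. Let $X,Y$ be independent, each of min-entropy at least $r-r^\kappa$. Let $(f_i,g_i)$ be at most $r^\kappa$ pairs of functions without fixed points. Then $\mathrm{nm}(X,Y)$ is $2^{-r^\kappa}$-close to uniform jointly with all the bits $\mathrm{nm}(f_i(X),g_i(Y))$.

**(T4) Linear seeded extractors [Tre01, RRV02].** For $k\ge\log^4(n/\varepsilon)$, there are explicit linear maps $E_\sigma:\mathbb F_2^n\to\mathbb F_2^{\lfloor k/2\rfloor}$, indexed by seeds of length $O(\log^3(n/\varepsilon))$. For a uniform independent seed $\sigma$, $E_\sigma X$ is $\varepsilon$-close to uniform whenever $H_\infty(X)\ge k$.

**(T5) Weil's bound [MM91].** Let $\psi$ be a nontrivial additive character of $\mathbb F_{2^L}$, and let $x_1,\dots,x_j$ be distinct, with $j\ge1$. With the convention $0^{-1}=0$,
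$$\Big|\sum_y\psi\Big(\sum_i(y+x_i)^{-1}\Big)\Big|\le3j\,2^{L/2}.$$

We also use the standard fact that conditioning on an $r$-bit variable reduces min-entropy by at most $r+\log(1/\gamma)$, except with probability $\gamma$.

**A linear hash.** Let $d$ be even, and view $s\in\mathbb F_2^d$ as a pair $(s',s'')\in\mathbb F_{2^{d/2}}^2$. For $y\in\mathbb F_2^\nu$, let $h_s(y)$ be the first $e$ bits of $s''\sum_i y_i(s')^{i-1}$. This is linear in $y$. Distinct inputs collide with probability at most $2^{-e}+\nu2^{-d/2}$.

If $H_\infty(Y)\ge d$ and $e+\log(2\nu)\le d/50$, the leftover hash lemma gives
$$\mathbb E_s\,\Delta(h_s(Y),U_e)\le\tfrac12\sqrt{2^e(2^{-d}+\nu2^{-d/2})}\le2^{-0.24d}.\tag{1}$$

**Lemma 3.** There is an absolute constant $c_0$ with the following property. Let $0<\beta\le1/2$ and $c_0\log(n/\beta)\le d\le n$. Let $N\ge n(d/\beta)^{c_0}$ be a power of two. There are linear maps $G_1,\dots,G_N:\mathbb F_2^n\to\mathbb F_2^d$, each computable in time $\mathrm{poly}(n,\log N)$, such that for any sets $H_j$ of size at most $R\le2^{0.9d}$,
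$$\big|\{x:\ G_jx\in H_j\text{ for at least }\beta N\text{ indices }j\}\big|\le 2R/\beta\le2^d.$$

*Proof.* Compose two families from (T1), using all pairs of indices.

For the first, take $\nu=n$, $h=2$, $\mu=d$, and let $q_1$ be the least power of two that is at least $8nd/\beta$. Its output has at most $d^2$ bits.

For the second, put $g=\lceil\log(4d^3/\beta)\rceil$ and take
$$\nu=d^2,\qquad q_2=2^{50g},\qquad h=2^{49g},\qquad \mu=\lfloor d/(50g)\rfloor.$$
Its output has at most $d$ bits. Pad with zeros where needed. For large $c_0$, the number $K=h^\mu$ satisfies
$$2^d\ge K\ge2^{0.98d-49g}\ge2^{0.95d}>2R/\beta.$$
Also $q_1q_2\le n(d/\beta)^{c_0}$, so repeating the composed maps equally often gives exactly $N$ maps.

Each stage loses at most a $\beta/4$ fraction. Hence $\mathbb E_j|G_j(S)|\ge(1-\beta/2)|S|$ whenever $|S|\le K$. If $S$ lies in the set being counted, then also $\mathbb E_j|G_j(S)|\le R+(1-\beta)|S|$. So every such $S$ of size at most $K$ has size at most $2R/\beta<K$, which proves the lemma. ∎

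**Lemma 4.** Let $f$ map subsets of $[M]$ to $[-1,1]$. For every $W\subseteq[M]$,
$$\Big|f(W)-\sum_{S\subseteq W,\ |S|\le J}\ \sum_{S'\subseteq S}(-1)^{|S\setminus S'|}f(S')\Big|\le3^{J+1}\binom{|W|}{J+1}.$$

*Proof.* If $|W|\le J$, the left side vanishes by Möbius inversion. Otherwise it is at most $1+\sum_{j\le J}2^j\binom{|W|}j$. Now use $\binom{|W|}j\le\binom{|W|}{J+1}\binom{J+1}j$. ∎

## 3. Breaking correlations with geometric lengths

Let $T$ be a sufficiently large even integer. Put
$$e=T^{\lceil4/\kappa\rceil},\qquad d_1=T^2e,\qquad d_2=T^2d_1,\qquad d_3=T^2d_2.$$
For $(s,w,y)\in\mathbb F_2^{d_1}\times\mathbb F_2^{d_2}\times\mathbb F_2^{d_3}$ and a label $\alpha\in\{0,1\}^T$, define $\mathrm{CB}(s,w,y;\alpha)$ as follows.

1. Compute $u=h_s(y)\in\mathbb F_2^e$, and let $\bar u$ be its first $T^2$ bits.
2. Apply (T2), with error $\gamma=2^{-2T}$, to source $w$ and seed $\bar u$. Call the $e$-bit output $q$.
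3. Output $(-1)^{\mathrm{nm}(u\alpha,\,q\alpha)}$, where $u\alpha$ and $q\alpha$ are concatenations.

A *rectangle* is a set $\mathcal R=\mathcal A\times\mathcal B$. Given independent $A,B$, we also write $\mathcal R$ for the event $(A,B)\in\mathcal R$. For a map $G$ with $d$ output bits, call a value $b$ of $B$ *light for $G$* if $\Pr[GB=Gb]\le2^{-0.9d}$. Define light values of $A$ in the same way.

**Lemma 5.** Let $A,B\in\mathbb F_2^n$ be independent, and let $1\le t\le T$. For $i\in[t]$, let $\Lambda_i=(\Lambda_i^1,\Lambda_i^2,\Lambda_i^3)$ be linear maps with output lengths $d_1,d_2,d_3$. Let the labels $\alpha_i$ be distinct. Suppose that for every $(a,b)$ in a rectangle $\mathcal R$, the value $b$ is light for $\Lambda_1^1$ and $\Lambda_1^2$, and $a$ is light for $\Lambda_1^3$. Then
$$\Big|\mathbb E\Big[1_{\mathcal R}\prod_{i=1}^t\mathrm{CB}(\Lambda_i(A+B);\alpha_i)\Big]\Big|\le2^{-T}.$$

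*Proof.* We may assume $\Pr[\mathcal R]\ge2^{-T}$. Condition on $\mathcal R$. Then $A,B$ remain independent, and each of $\Lambda_1^1B$, $\Lambda_1^2B$, $\Lambda_1^3A$ has min-entropy rate at least $0.89$.

Write $s_i,w_i,u_i,\bar u_i,q_i$ for the strings in the $i$th evaluation. Reveal, in order,
$$\Pi_1=(\Lambda_i^1A,\Lambda_i^2A)_{i\le t},\qquad \Pi_2=(s_i,h_{s_i}(\Lambda_i^3B))_{i\le t},\qquad \Pi_3=(\bar u_i)_{i\le t}.$$
Their lengths are at most $2Td_2$, $2Td_1$ and $T^3$.

After $\Pi_1$ is fixed, all $s_i,w_i$ are functions of $B$. After $\Pi_2$ is fixed, all $u_i$ are functions of $A$, by linearity of the hash. After $\Pi_3$ is fixed, all $q_i$ are functions of $B$. Each message thus depends on only one source, given the earlier messages. So $A,B$ stay conditionally independent throughout. Write $\Pi=(\Pi_1,\Pi_2,\Pi_3)$.

*The string $u_1$.* Except with probability $\gamma$ over $\Pi_1$, the min-entropy of $\Lambda_1^3A$ is at least $0.89d_3-2Td_2-2T\ge d_1$. The seed $s_1$ is independent of it and has min-entropy at least $0.89d_1$. By (1), the average hashing error is at most $2^{0.11d_1-0.24d_1}\le\gamma$. Therefore
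$$\mathbb E_{\Pi_1,\Pi_2}\,\Delta\big((u_1\mid\Pi_1,\Pi_2),U_e\big)\le2\gamma.$$

*The string $q_1$.* Except with probability $\gamma$ over $(\Pi_1,\Pi_2)$, the min-entropy of $w_1$ is at least $0.89d_2-2Td_1-2T\ge d_2/2$. The seed $\bar u_1$ is conditionally independent of $w_1$ and is on average $2\gamma$-close to uniform. Revealing $\Pi_3$ does not change the conditional law of $B$. By (T2),
$$\mathbb E_\Pi\,\Delta\big((q_1\mid\Pi),U_e\big)\le4\gamma.$$

*The output.* A distribution at distance $\delta$ from $U_e$ gives mass at most $2\delta$ to points of probability above $2^{1-e}$. So the following three conditions, whose conjunction we call $\mathcal E$, hold except with probability $13\gamma$:

- the value of $u_1$ has probability at most $2^{1-e}$ given $\Pi_1,\Pi_2$;
- the value of $\Pi_3$ has probability at least $\gamma2^{-T^3}$ given $\Pi_1,\Pi_2$;
- the value of $q_1$ has probability at most $2^{1-e}$ given $\Pi$.

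Discard the complement of $\mathcal E$, and also the transcripts with $\Pr[\mathcal E\mid\Pi]<1/2$. In total this discards probability at most $26\gamma$.

Condition on a remaining transcript and on $\mathcal E$, which is a rectangle once the transcript is fixed. The tuples $(u_i)_i$ and $(q_i)_i$ are independent. Both $u_1\alpha_1$ and $q_1\alpha_1$ have min-entropy within $T^3+3T+2\le(e+T)^\kappa$ of their length.

Write $(u_i)_{i>1}$ as a function of $u_1$ and independent auxiliary randomness. Do the same for $(q_i)_{i>1}$, and fix the auxiliary randomness. The maps $u_1\alpha_1\mapsto u_i\alpha_i$ and $q_1\alpha_1\mapsto q_i\alpha_i$ have no fixed points, because the labels differ. Extend them to all other strings by flipping a bit.

By (T3), the product has conditional bias at most $2^{1-T^4}$. Finally, $26\gamma+2^{1-T^4}\le2^{-T}$. ∎

## 4. Electing a seed

### Parameters and construction

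Put $\ell=\lceil\log(n/\varepsilon)\rceil$. After adjusting $C$, we may replace $\log(n/\varepsilon)$ by $\ell$ in both theorems. In both, all entropies are then at least $\ell^C$. In particular $n\ge\ell^C$ and $\ell\ge\log n\ge C$.

Implicit constants never depend on $C$, which is chosen last. Since $2^{-\ell}\le\varepsilon/n$, it suffices to obtain error $O(2^{-\ell})$.

Set
$$J=\ell^2,\qquad \zeta=2^{-\ell^4},\qquad T=2\ell^6,$$
and take $d_1,d_2,d_3=\ell^{O(1)}$ from Section 3. Make the following choices.

- Let $N$ be the least power of two that is at least $n(d_3\ell^2)^{c_0}$. Thus $N=n\ell^{O(1)}\le n^2$.
- Let $p=2^{-g}$, with $g$ an integer, satisfy $10c_0\log n\le pN<20c_0\log n$. Thus $g\le2\ell$.
- Put $\theta=(1-p)^N$, and let $M$ be the power of two with $8\ell\le M\theta<16\ell$.

Since $4^{-pN}\le\theta\le2^{-pN}$, we have $n^{10c_0}\le M\le n^{O(1)}$. We will often use the consequence
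$$(3M)^{J+1}\zeta=2^{O(\ell^3)-\ell^4}\le2^{-2\ell}.\tag{2}$$

For each $r\in\{1,2,3\}$, take two families from Lemma 3, both with output length $d_r$:

- $(P_j^r)_{j\in[N]}$, with $\beta=\ell^{-2}$;
- $(Q_v^r)_{v\in[M]}$, with $\beta=1/(6N)$.

Put $\Lambda_{vj}^r=P_j^r+Q_v^r$. Encode the triples $(v,j,i)\in[M]\times[N]\times[g]$ as distinct $T$-bit labels. Define the *veto*
$$Z_{vj}(x)=\prod_{i=1}^g\frac{1+\mathrm{CB}(\Lambda_{vj}x;\,(v,j,i))}{2}\in\{0,1\}.$$
Each veto is a function of at most $3d_3$ linear forms in $x$.

The set of *survivors* is
$$W(x)=\{v\in[M]:Z_{vj}(x)=0\text{ for all }j\in[N]\}.$$
Let $V_S(x)$ be the indicator of $S\subseteq W(x)$. For $S\subseteq[M]$, let $z(S)\in[M]^\ell$ list its $\ell$ smallest elements in increasing order. If $|S|<\ell$, let $z(S)$ be a fixed default tuple. The elected seed is $z(W(x))$. It is computable in time $n^{O(1)}$.

### Analysis

In this section $A,B$ are independent, each has min-entropy at least $\ell^C$, and $W=W(A+B)$.

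**Proposition 6.** For every rectangle $\mathcal R$ and every $S$ with $|S|\le J+1$,
$$\Pr[\mathcal R\text{ and }S\subseteq W]\le(2\theta)^{|S|}\Pr[\mathcal R]+2\zeta.\tag{3}$$
Moreover,
$$3^{J+1}\,\mathbb E\binom{|W|}{J+1}\le2^{-\ell},\tag{4}$$
and $\Pr[|W|<\ell]=O(2^{-\ell})$.

*Proof.* Call $(v,j)$ *good* for $(a,b)$ if $b$ is light for $\Lambda_{vj}^1$ and $\Lambda_{vj}^2$, and $a$ is light for $\Lambda_{vj}^3$. Otherwise call it *bad*. The event that a specified set of pairs is good is a rectangle. Call $v$ *clean* if all pairs $(v,j)$ are good.

**Step 1: few pairs are bad.** Fix $r$. Let $Y=B$ if $r\le2$, and $Y=A$ if $r=3$. Let $H_{vj}$ be the set of values of $\Lambda_{vj}^rY$ with probability above $2^{-0.9d_r}$. It has size at most $2^{0.9d_r}$.

For each $v$ and each shift $c\in\mathbb F_2^{d_r}$, apply Lemma 3 to $(P_j^r)_j$ with the sets $H_{vj}+c$. For each $j$ and each $c$, do the same with $(Q_v^r)_v$. Altogether at most $(M+N)2^{2d_r}$ inputs are exceptional.

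For any other input $y$, we may take $c=Q_v^ry$ in the first application and $c=P_j^ry$ in the second. Now sum over $r$. Except with probability $3(M+N)2^{2d_3-\ell^C}\le\zeta$, both of the following hold:

- every $v$ has at most $3N/\ell^2\le1/(2p)$ bad pairs;
- every $j$ has at most $M/(2N)$ bad pairs, so at least $M/2$ candidates are clean.

Call this event $\Omega$.

**Step 2: good vetoes behave independently.** Fix $S$ with $|S|\le J+1$. Let $I_S$ be the random set of good pairs in $S\times[N]$, and let $K$ be the number of pairs in $I_S$ whose veto equals 1. We claim that, for every rectangle $\mathcal R$,
$$\big|\Pr[\mathcal R\text{ and }K=0]-\mathbb E[1_{\mathcal R}(1-p)^{|I_S|}]\big|\le\zeta.\tag{5}$$

Put $t=\ell^4$. For a fixed $I\subseteq S\times[N]$ with $|I|\le t$, the event $\mathcal R_I=\mathcal R\cap\{I\subseteq I_S\}$ is a rectangle. Expand $\prod_{(v,j)\in I}Z_{vj}$ into products of CB values. Each nonconstant product has at most $tg\le T$ factors, so Lemma 5 gives
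$$\Big|\mathbb E\Big[1_{\mathcal R_I}\prod_{(v,j)\in I}Z_{vj}\Big]-p^{|I|}\Pr[\mathcal R_I]\Big|\le2^{-T}.$$
Given $(A,B)$, let $K^*$ be binomial with parameters $|I_S|$ and $p$. Summing over $I$ yields
$$\sum_{i\le t}\Big|\mathbb E\,1_{\mathcal R}\binom Ki-\mathbb E\,1_{\mathcal R}\binom{K^*}i\Big|\le(|S|N+1)^t2^{-T}\le\zeta/2.$$
Since $|S|Np=O(\ell^3)$, we also have $\mathbb E\binom{K^*}t\le(|S|Np)^t/t!\le4^{-t}$. Apply the Bonferroni inequality
$$\Big|1_{K=0}-\sum_{i<t}(-1)^i\binom Ki\Big|\le\binom Kt$$
to both $K$ and $K^*$. The left side of (5) is then at most $\zeta/2+2\cdot4^{-t}\le\zeta$.

**Step 3: upper bounds.** If $S\subseteq W$, then $K=0$. On $\Omega$, Bernoulli's inequality gives $(1-p)^{|I_S|}\le(2\theta)^{|S|}$. So (5) implies (3). Summing (3) over sets of size $J+1$ and using (2) gives
$$3^{J+1}\,\mathbb E\binom{|W|}{J+1}\le\frac{(96\ell)^{J+1}}{(J+1)!}+2(3M)^{J+1}\zeta\le2^{-\ell}.$$

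**Step 4: enough survivors.** Let $\mathcal C$ be the random set of clean candidates. Form $W^*$ by keeping each element of $\mathcal C$ independently with probability $\theta$. Applying (5) to the rectangle $\{S\subseteq\mathcal C\}$ gives
$$\big|\Pr[S\subseteq W\cap\mathcal C]-\Pr[S\subseteq W^*]\big|\le\zeta\qquad(|S|\le J).$$
The bound (4) also holds for $W\cap\mathcal C$ and, by the same calculation, for $W^*$. Apply Lemma 4 to both sets with $f(S)=1_{|S|<\ell}$, and use (2). This gives
$$\Pr[|W\cap\mathcal C|<\ell]\le\Pr[|W^*|<\ell]+O(2^{-\ell}).$$
On $\Omega$ we have $|\mathcal C|\ge M/2$. Markov's inequality for $2^{-|W^*|}$ therefore gives
$$\Pr[|W^*|<\ell]\le\zeta+2^\ell(1-\theta/2)^{M/2}\le\zeta+2^{-\ell}.\qquad∎$$

The next proposition lets us use the elected seed even though it depends on the source.

**Proposition 7.** For each $z\in[M]^\ell$, let $F_z(a,b)\in[-1,1]$ be a function and let $\mathcal G_z$ be a rectangle. Suppose that:

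1. $\mathbb E_z\Pr[(A,B)\notin\mathcal G_z]\le4n^{-\ell}$, where $z$ is uniform;
2. $\big|\mathbb E[1_{\mathcal G_z}V_S(A+B)F_z(A,B)]\big|\le3\zeta$ for every $z$ and every $S$ with $|S|\le J$.

Then $|\mathbb E\,F_{z(W)}(A,B)|=O(2^{-\ell})$.

*Proof.* The complement of a rectangle is a disjoint union of two rectangles. Apply (3) to the set of entries of each increasing tuple $z$, and sum over $z$:
$$\Pr[|W|\ge\ell,\ (A,B)\notin\mathcal G_{z(W)}]\le4(2M\theta/n)^\ell+4M^\ell\zeta=O(2^{-\ell}).$$
Define $f_{a,b}(S)=1_{\mathcal G_{z(S)}}(a,b)F_{z(S)}(a,b)$. Since also $\Pr[|W|<\ell]=O(2^{-\ell})$, it suffices to bound $\mathbb E f_{A,B}(W)$.

Apply Lemma 4 separately at each $(a,b)$, and use (4). Up to error $2^{-\ell}$, this expectation equals
$$\sum_{|S|\le J}\ \sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\,\mathbb E\big[V_S(A+B)f_{A,B}(S')\big].$$
There are at most $(3M)^J$ terms, each of absolute value at most $3\zeta$. Now use (2). ∎

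**The map selected by the seed.** For $\ell^3\le d\le n$, Lemma 3 with $\beta=n^{-\ell}$ gives linear maps
$$G_z:\mathbb F_2^n\to\mathbb F_2^d,\qquad z\in[M]^\ell.$$
Its hypothesis holds because $M^\ell\ge n^{10c_0\ell}\ge n(dn^\ell)^{c_0}$. The extractor evaluates only one of these maps, which takes polynomial time.

Suppose that $H_\infty(Y)\ge k'$, where $\ell^3\le k'\le d$. Apply Lemma 3 to the sets of values of $G_zY$ with probability above $2^{-0.9k'}$. We get
$$\Pr_{z,\ y\sim Y}\big[\Pr[G_zY=G_zy]>2^{-0.9k'}\big]\le n^{-\ell}+2n^\ell2^{-0.1k'}\le2n^{-\ell}.\tag{6}$$

## 5. Sumset sources

We first apply Karatsuba's moment method to the inverse function.

**Lemma 8.** Let $k$ be large and $k\le L\le2^{k/20}$. Suppose $\mu,\nu:\mathbb F_{2^L}\to\mathbb R$ satisfy
$$\|\mu\|_1,\|\nu\|_1\le1,\qquad\|\mu\|_\infty\le2^{-0.9k},\qquad\|\nu\|_\infty\le2^{-0.8L}.$$
Then every nontrivial additive character $\psi$ satisfies
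$$\Big|\sum_{x,y}\mu(x)\nu(y)\psi\big((x+y)^{-1}\big)\Big|\le2^{-k/20}.$$

*Proof.* Call the left side $\Sigma$, and put $r=\lceil L/k\rceil\le2L/k$. By Hölder's inequality,
$$\Sigma^{2r}\le2^{-0.8L}\sum_{x_1,\dots,x_{2r}}\prod_i|\mu(x_i)|\ \Big|\sum_y\psi\Big(\sum_i(x_i+y)^{-1}\Big)\Big|.$$
Tuples in which every value occurs an even number of times have total weight at most $(2r)^r2^{-0.9kr}\le2^{-0.8L}$. For every other tuple, cancel equal pairs and apply (T5). Thus
$$\Sigma^{2r}\le2^{-0.8L}\big(2^{0.2L}+6r2^{L/2}\big)\le2^{-0.2L}.$$
Taking roots proves the lemma. ∎

**Proof of Theorem 2.** Take the maps $G_z$ with output length $L=k_2$, and identify their range with $\mathbb F_{2^L}$. Define
$$\mathrm{Out}_z(x)=\text{the first }m\text{ bits of }(G_zx)^{-1},\qquad \mathrm{Ext}(x)=\mathrm{Out}_{z(W(x))}(x).$$

Fix a test $\tau(a,u)\in[0,1]$, and put
$$F_z(a,b)=\tau(a,\mathrm{Out}_z(a+b))-\mathbb E\,\tau(a,U_m).$$
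The argument for a test $\tau(b,u)$ is identical. Let
$$\mathcal G_z=\{a:\Pr[G_zA=G_za]\le2^{-0.9k_1}\}\times\{b:\Pr[G_zB=G_zb]\le2^{-0.9k_2}\}.$$
Condition 1 of Proposition 7 follows from (6). It remains to check condition 2, so fix $z$ and $S$ with $|S|\le J$.

**Step 1: approximate survival.** We use the Chebyshev approximation to NOR [NS94]. Put
$$\rho=\lfloor k_1/(\ell^7d_3)\rfloor\ge1,\qquad D=2\rho\ell^4.$$
Partition $[N]$ into $\rho^2$ blocks, possibly empty, of size at most $N/\rho^2+1$. Let $O_i(x)$ be the OR of the vetoes $Z_{vj}(x)$ with $v\in S$ and $j$ in block $i$. Then $V_S$ is the NOR of the bits $O_i$.

Let $\mathrm{Ch}_D$ be the Chebyshev polynomial of degree $D$, and set
$$P=\frac{\mathrm{Ch}_D\big(1+\rho^{-2}(1-\sum_iO_i)\big)}{\mathrm{Ch}_D(1+\rho^{-2})}.$$
If $V_S=1$, then $P=1$. Otherwise the numerator has absolute value at most 1. The denominator is at least $\frac12(1+1/\rho)^D\ge2^{2\ell^4-1}$. Hence $|P-V_S|\le\zeta$ at every input.

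The absolute values of the coefficients of $\mathrm{Ch}_D$ sum to at most $3^D$. Those of its argument sum to at most 3. So $P$, as a polynomial in the $O_i$, has total absolute coefficient weight at most $9^D\le2^{k_1/100}$.

Each monomial involves at most $D$ blocks. It therefore has the form $\chi(\pi x)$, where $\chi$ is Boolean and $\pi$ is linear. The output length of $\pi$ is at most
$$3d_3JD\Big(\frac N{\rho^2}+1\Big)\le\frac{12\ell^{13}d_3^2N}{k_1}+\frac{6k_1}{\ell}\le\frac{k_2}{20}.$$
The last inequality uses $N=n\ell^{O(1)}$ and $k_1k_2\ge n\ell^C$.

**Step 2: bound each monomial.** Expand the test in characters of its $m$-bit argument. The constant character cancels in $F_z$. So $\mathbb E[1_{\mathcal G_z}\chi(\pi(A+B))F_z]$ is a sum of fewer than $2^m$ terms of the form
$$\mathbb E\Big[\chi(\pi A+\pi B)\,\phi(A)\,\phi'(B)\,\psi\big((G_zA+G_zB)^{-1}\big)\Big].\tag{7}$$
Here $\psi$ is nontrivial, $|\phi|,|\phi'|\le1$, and $\phi,\phi'$ vanish outside the respective sides of $\mathcal G_z$.

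Split according to the value $c$ of $\pi B$. Values with probability below $2^{-L/10}$ have total probability at most $2^{-L/20}$. For any other $c$, define
$$\mu(x)=\mathbb E[\chi(\pi A+c)\phi(A)1_{G_zA=x}],\qquad \nu(y)=\mathbb E[\phi'(B)1_{G_zB=y}\mid\pi B=c].$$
These satisfy Lemma 8 with $k=k_1$. Hence (7) has absolute value at most $2\cdot2^{-k_1/20}$.

Combining the two steps,
$$\big|\mathbb E[1_{\mathcal G_z}V_SF_z]\big|\le\zeta+2^{k_1/100}\cdot2^m\cdot2^{1-k_1/20}\le2\zeta.$$
By Proposition 7, every test has advantage $O(2^{-\ell})\le\varepsilon$. ∎

## 6. Affine sources

We need a correlation bound for the XOR of majorities. I recall the statement, and the idea of proving it by a rank argument, from 2026 work of Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola. I could not consult their text, so I give a full proof and claim no novelty for it.

**Lemma 9.** Let $s$ be odd, and let $x_1,\dots,x_r\in\mathbb F_2^s$ be independent and uniform. Every $\mathbb F_2$-polynomial $P$ of degree at most $D$ satisfies
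$$\Big|\mathbb E(-1)^{P(x_1,\dots,x_r)+\sum_i\mathrm{Maj}(x_i)}\Big|\le(2D/\sqrt s)^r.$$

*Proof.* Identify functions with multilinear polynomials over $\mathbb F_2$.

*One block.* Let $\mathcal L$ be the span of the monomials of degree below $s/2$, and $\mathcal H$ the span of the others. By containment and dimension, $\mathcal H$ is exactly the space of functions that vanish wherever $\mathrm{Maj}=0$. So multiplication by $\mathrm{Maj}$ maps $\mathcal L$ into $\mathcal H$. It is injective, because a polynomial of degree at most $(s-1)/2$ that vanishes on a Hamming ball of that radius is zero.

Order the monomials by degree, breaking ties arbitrarily. Build a basis $\mathcal B$ of $\mathcal L$ by processing its monomials in increasing order. To each one, add earlier basis elements until the resulting $b$ has the property that $\mathrm{Maj}\cdot b$ has a new leading monomial. This elimination terminates by injectivity, and it does not change the leading monomial of $b$.

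The $2^s$ functions $b$ and $\mathrm{Maj}\cdot b$, for $b\in\mathcal B$, now have distinct leading monomials. So, for every $j$, those of degree at most $j$ span all polynomials of degree at most $j$.

Define $\mathrm{gap}(b)=\deg(\mathrm{Maj}\cdot b)-\deg b$. If $\mathrm{gap}(b)\le D$, then $\deg b$ is one of the $D$ largest integers below $s/2$. Each degree has at most $2^s/\sqrt s$ monomials. Hence at most a $2D/\sqrt s$ fraction of $\mathcal B$ has gap at most $D$.

*All blocks.* The functions
$$e_{b,c}=\prod_{i=1}^r b_i(x_i)\,\mathrm{Maj}(x_i)^{c_i},\qquad b\in\mathcal B^r,\ c\in\{0,1\}^r,$$
form a basis with the same spanning property for total degree. Order them by degree, then lexicographically by $c$, and then arbitrarily.

Let $f=P+\sum_i\mathrm{Maj}(x_i)$. Writing $1_i$ for the $i$th unit vector,
$$f\,e_{b,c}=\Big(P+\sum_ic_i\Big)e_{b,c}+\sum_{i:\,c_i=0}e_{b,c+1_i}.$$
Suppose some $b_i$ has gap greater than $D$, and let $i(b)$ be the first index with the largest gap. If $c_{i(b)}=0$, the leading basis element of $f e_{b,c}$ is $e_{b,c+1_{i(b)}}$. These leading elements are distinct for distinct pairs $(b,c)$.

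So multiplication by $f$ has rank at least $\frac12\big(1-(2D/\sqrt s)^r\big)2^{sr}$. This rank equals $|f^{-1}(1)|$. Replacing $P$ by $P+1$ gives the same lower bound for $|f^{-1}(0)|$, and the lemma follows. ∎

**Proof of Theorem 1.** We first extract $\ell$ bits. Put
$$D=3d_3\ell^4,\qquad s=16D^2+1,\qquad r=\ell^4+\ell,\qquad e'=\ell rs,\qquad d=2\lfloor k/4\rfloor.$$
Take the maps $G_z$ with output length $d$, and the hashes $h_\sigma:\mathbb F_2^n\to\mathbb F_2^{e'}$ with $d$-bit seeds. Since $e'=\ell^{O(1)}$ and $k\ge\ell^C$, the bound (1) applies.

To compute $\mathrm{Out}_z(x)$, form $h_{G_zx}(x)$ and split it into $\ell$ groups, each consisting of $r$ blocks of $s$ bits. For each group, output the XOR of its $r$ majorities. Define
$$\mathrm{Ext}_0(x)=\mathrm{Out}_{z(W(x))}(x).$$

Let $X$ be uniform on a coset of a subspace $\mathcal V$ of dimension at least $k$. Write $X=A+B$, where $A$ is uniform on that coset and $B$ is independent and uniform on $\mathcal V$. For a test $\tau:\mathbb F_2^\ell\to[0,1]$, put
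$$F_z(a,b)=\tau(\mathrm{Out}_z(a+b))-\mathbb E\,\tau(U_\ell).$$
Let $\mathcal G_z$ be the whole space if $\dim G_z\mathcal V\ge0.9d$, and empty otherwise. Condition 1 of Proposition 7 follows from (6) with $k'=d$.

For condition 2, fix $z$ with $\dim G_z\mathcal V\ge0.9d$, and fix $S$ with $|S|\le J$.

**Step 1: approximate survival.** Each veto has degree at most $3d_3$. Following Razborov [Razb87], take $\ell^4$ independent random $\mathbb F_2$-linear combinations $R_i$ of the vetoes indexed by $S\times[N]$. Set $P=\prod_i(1+R_i)$. At each input, $P\ne V_S$ with probability at most $\zeta$. So we can fix a choice with
$$\deg P\le D,\qquad\Pr[P(X)\ne V_S(X)]\le\zeta.$$

**Step 2: the hash is onto.** Given $\sigma=G_zX$, the source $X$ is uniform on a coset of $\mathcal V_0=\mathcal V\cap\ker G_z$. This subspace does not depend on $\sigma$, and it has dimension at least $k-d\ge d$.

If $h_\sigma(\mathcal V_0)\ne\mathbb F_2^{e'}$, the hash of a uniform element of $\mathcal V_0$ is at distance at least $1/2$ from uniform. By (1), this happens for at most a $2^{1-0.24d}$ fraction of all seeds. Since $H_\infty(G_zX)\ge0.9d$, it happens for $\sigma=G_zX$ with probability at most $2^{1-0.14d}\le\zeta$.

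**Step 3: apply the correlation bound.** For any other $\sigma$, partition the coset of $\mathcal V_0$ into affine subspaces that $h_\sigma$ maps bijectively onto $\mathbb F_2^{e'}$. On each piece, $y=h_\sigma(X)$ is uniform and $X$ is an affine function of $y$. So $P$ has degree at most $D$ in $y$.

Every nonzero parity of the output is an XOR of at least $r$ majorities on disjoint blocks. Fix the variables outside those blocks and apply Lemma 9. The parity has correlation at most $2^{-r}$ with both $1$ and $(-1)^P$.

As a real-valued function, $P=(1-(-1)^P)/2$. Expanding $\tau$ in characters gives $|\mathbb E[PF_z]|\le2^{\ell-r}=\zeta$ on each piece.

The three steps give $|\mathbb E[V_SF_z]|\le3\zeta$. By Proposition 7, $\mathrm{Ext}_0$ has error at most $\varepsilon$.

**Step 4: lengthen the output.** We use the method of [GRS06, Sha08]. Take the maps $E_\sigma$ from (T4), with error $\varepsilon/2$ and seed length $m_0=O(\log^3(n/\varepsilon))$.

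Construct $\mathrm{Ext}_0$ for dimension $\lceil k/2\rceil$ and error $\varepsilon'=\varepsilon2^{-m_0}$, and keep $m_0$ of its output bits. This is possible after increasing $C$, because $m_0\le\log(n/\varepsilon')=O(\log^3(n/\varepsilon))$. Define
$$\mathrm{Ext}(x)=E_{\mathrm{Ext}_0(x)}\,x.$$

Fix $\sigma$ and a possible value $y$ of $E_\sigma X$. Conditioned on $E_\sigma X=y$, the source is affine of dimension at least $\lceil k/2\rceil$. Therefore
$$\big|\Pr[\mathrm{Ext}_0(X)=\sigma,\ E_\sigma X=y]-2^{-m_0}\Pr[E_\sigma X=y]\big|\le\varepsilon'\Pr[E_\sigma X=y].$$
Sum over $\sigma$ and $y$. The distance between $\mathrm{Ext}(X)$ and the output of (T4) on an independent uniform seed is at most $2^{m_0}\varepsilon'/2=\varepsilon/2$. Hence $\mathrm{Ext}(X)$ is $\varepsilon$-close to uniform. ∎
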